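\documentclass{amsart}
\usepackage{amssymb,amsmath}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{mainclly}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem*{def*}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\htop}{h_{\mathrm{top}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}

\title[Topological stability on surfaces]{Topological stability and topological hyperbolicity on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse to Walters' stability theorem on surfaces: if an orientation-preserving $C^{1+\alpha}$ diffeomorphism of a closed orientable surface is topologically stable, then its non-wandering set is expansive. Such a diffeomorphism therefore has the L-shadowing property and decomposes into topologically hyperbolic basic sets. If it preserves area, it is conjugate to a linear Anosov map. The main tool is a Nielsen--Thurston theorem with $C^0$ control: relative to a sufficiently dense finite invariant set, a representative of least entropy can be found close to the given map.
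\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Hyperbolicity was introduced to explain why some chaotic systems survive perturbation. In the $C^1$ topology the explanation is complete: Ma\~n\'e \cite{Ma} proved that structural stability forces the non-wandering set to be hyperbolic. For perturbations that are only $C^0$ small one cannot expect a conjugacy, and the appropriate notion is the following one, due to Walters \cite{W1}.

\begin{def*}
A homeomorphism $f$ of a compact metric space $(X,d)$ is \emph{topologically stable} if for every $\eps>0$ there is $\delta>0$ such that, for every homeomorphism $g$ with $d(g,f)<\delta$ in the uniform distance, there is a continuous map $h\colon X\to X$ satisfying
$$h\circ g=f\circ h \qquad\text{and}\qquad d(h,\mathrm{id})<\eps.$$
\end{def*}

Anosov diffeomorphisms are topologically stable \cite{W1}, and so are Axiom A diffeomorphisms with strong transversality \cite{Ni}. Walters \cite{W2} isolated the two properties responsible for this. A homeomorphism is \emph{expansive} if distinct orbits always separate by some fixed distance. It has the \emph{shadowing property} if for every $\eps>0$ there is $\tau>0$ such that each sequence with $d(f(x_j),x_{j+1})<\tau$, called a $\tau$-pseudo-orbit, stays within $\eps$ of a true orbit. Systems with both properties are called \emph{topologically hyperbolic}, and they are topologically stable.

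The $C^0$ counterpart of Ma\~n\'e's theorem would say that topological stability forces the non-wandering set $\Omega(f)$ to be topologically hyperbolic. On manifolds of dimension at least two, stability does imply shadowing \cite{W2}, so the problem is expansivity. Yano \cite{Ya} solved it on the circle, and Fleming and Hurley \cite{FH} studied the converse problem for flows on surfaces. For diffeomorphisms, Hurley obtained necessary conditions on the chain recurrent set \cite{Hu1} and recovered Axiom A by assuming structural stability as well \cite{Hu2}. Moriyasu \cite{Mor} recovered it in the $C^1$ interior of the set of topologically stable diffeomorphisms.

Shadowing alone is far from enough. Artigue, Carvalho, Cordeiro and Vieitez \cite{ACCV} studied the stronger \emph{L-shadowing property}, which asks in addition that the shadowing error tend to zero in both time directions whenever the jumps do. They showed that it holds for some non-expansive pseudo-Anosov maps of the sphere, and that its non-expansive classes contain arbitrarily small semi-horseshoes. Our main result says that no stable surface diffeomorphism lies beyond topological hyperbolicity in this way. It assumes nothing about the derivative along orbits and nothing about the stability of nearby maps.

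\begin{mainthm}\label{main}
Let $f$ be an orientation-preserving $C^{1+\alpha}$ diffeomorphism, $\alpha>0$, of a closed connected orientable surface $S$. If $f$ is topologically stable, then its restriction to $\Omega(f)$ is expansive and has the shadowing property.
\end{mainthm}

It is proved in \cite{ACCV} that structurally stable diffeomorphisms have the L-shadowing property. On surfaces we can now replace structural stability by topological stability.

\begin{mainclly}\label{corL}
If $f$ is as in Theorem \ref{main} and is topologically stable, then $f$ has the L-shadowing property, and $\Omega(f)$ is a finite union of transitive topologically hyperbolic sets with dense periodic points.
\end{mainclly}

For conservative or transitive systems we obtain a classification.

\begin{mainclly}\label{corA}
Let $f$ be an orientation-preserving $C^{1+\alpha}$ diffeomorphism of $S$ such that $\Omega(f)$ has non-empty interior. Then $f$ is topologically stable if, and only if, $S$ is the torus and $f$ is topologically conjugate to a hyperbolic linear automorphism.
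\end{mainclly}

The difficulty is that $h$ need not be unique or injective. Destroying a small horseshoe by a perturbation gives no contradiction, since $h$ may cover it again with other orbits. We therefore need a perturbation all of whose orbits are under control, and we find it in Nielsen--Thurston theory \cite{Th,FLP,CB}.

Let $P$ be a finite invariant set of a surface homeomorphism $F$. Denote by $\lambda(F,P)$ the largest dilatation, per iterate, of the pseudo-Anosov pieces of the isotopy class of $F$ relative to $P$, with $\lambda(F,P)=1$ if there are none. The least entropy in this class is $\log\lambda(F,P)$. Representatives with minimal dynamics are studied in \cite{Ha,BH}, and relative to homoclinic orbits in \cite{Co}. We need one that is also close to $F$.

\begin{mainthm}\label{NT}
Let $F$ be an orientation-preserving homeomorphism of $S$. For every $\delta>0$ there is $\eta>0$ with the following property. If $P$ is finite, $F$-invariant and $\eta$-dense, then there is a homeomorphism $g$, isotopic to $F$ relative to $P$, such that
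$$d(g,F)<\delta\qquad\text{and}\qquad \htop(g)\leq\log\lambda(F,P).$$
\end{mainthm}

Homotopy classes of orbits can be recognized at a finite resolution, and this leads to the next result. For a compact invariant set $K$, let $N(K,n,\beta)$ be the least number of sets needed to cover $K$ whose first $n$ iterates all have diameter at most $\beta$. This quantity is submultiplicative in $n$, and the \emph{entropy at scale $\beta$} is
$$h(K,\beta)=\lim_{n\to\infty}\frac1n\log N(K,n,\beta)=\inf_{n\geq1}\frac1n\log N(K,n,\beta).$$

\begin{mainthm}\label{scale}
If $f$ is as in Theorem \ref{main} and is topologically stable, then for each chain recurrent class $\Lambda$ there is $\beta>0$ such that $\htop(f|_\Lambda)=h(\Lambda,\beta)$.
\end{mainthm}

Two orbits that are asymptotic in both directions and always very close would produce entropy below the scale $\beta$. So there are no such pairs, and a second use of stability turns this into expansivity.

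Our results have three limitations. The method is two-dimensional. Smoothness is needed to find hyperbolic periodic points, and orientation is needed in Lemmas \ref{lamination} and \ref{double}. Finally, we make no claim about the conjugacy class of $f$ on its wandering set.

The paper is organized as follows. In Section 2 we reduce Theorem \ref{main} to Theorem \ref{scale}. In Section 3 we prove a local form of Theorem \ref{NT}. In Section 4 we prove Theorem \ref{scale}, and in Section 5 we deduce Theorem \ref{main} and its corollaries.

\section{From entropy to expansivity}

Here and in Sections 4 and 5, $f$ is a topologically stable diffeomorphism as in Theorem \ref{main}. Then $f^{-1}$ is also topologically stable. We always take $\eps$ so small that the semiconjugacy $h$ is homotopic to the identity, and hence onto. By \cite{W2}, $f$ has the shadowing property, so $\Omega(f)$ is the chain recurrent set. The first assertions of the next lemma are essentially in \cite{Hu1}.

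\begin{lemma}\label{classes}
There are finitely many chain recurrent classes, and each contains a periodic point. There is $\eps_0>0$ such that every orbit staying within $\eps_0$ of a class $\Lambda$ lies in $\Lambda$. In particular $f|_\Lambda$ has the shadowing property. If $\Lambda$ is infinite, then hyperbolic saddles with transverse homoclinic points are dense in $\Lambda$.
\end{lemma}

\begin{proof}
By \cite{Sh}, $f$ is a uniform limit of Axiom A diffeomorphisms, so it is a factor of one, say $g$. The preimage of a class contains a minimal set, which lies in a basic set of $g$. The image of this basic set is transitive, so it is contained in the class. This proves the first sentence. If an orbit stays near $\Lambda$, then both of its limit sets lie in $\Lambda$, so it is chain recurrent and lies in $\Lambda$.

Suppose that $\Lambda$ is infinite, and let $x\in\Lambda$. Take a periodic orbit $O\subset\Lambda$ and a point $z\in\Lambda\setminus O$. For every $\tau$ there are two $\tau$-pseudo-orbits from $x$ to $x$, of the same length, such that at some time one is at $z$ and the other is on $O$. To get them, start with a loop through $O$ and lengthen it either by many turns around $O$ or by many copies of a loop through $z$. Shadowing all their concatenations gives an ergodic measure of positive entropy whose support comes arbitrarily close to $x$. This measure is hyperbolic by Ruelle's inequality. By Katok \cite{Ka}, its support is accumulated by saddles with transverse homoclinic points. These saddles are chain recurrent and near $\Lambda$, so they lie in $\Lambda$.
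\end{proof}

We say that $u\neq v$ form a \emph{$\beta$-small homoclinic pair} if $d(f^j(u),f^j(v))$ is at most $\beta$ for all $j$ and tends to zero as $|j|\to\infty$. The next proof adapts Moore's Garden of Eden argument \cite{Mo}.

\begin{proposition}\label{eden}
If a class $\Lambda$ satisfies $\htop(f|_\Lambda)=h(\Lambda,\beta)$, then it contains no $\beta/20$-small homoclinic pair.
\end{proposition}

\begin{proof}
Put $a=h(\Lambda,\beta)$. Separated sets in $\Lambda$, at any scale, grow at exponential rate at most $a$. Suppose that $u,v$ is such a pair, and let $\gamma\leq\beta/20$ be the largest distance between their iterates. Choose $\tau<\gamma/10$ such that $2\tau$-pseudo-orbits in $\Lambda$ are $\gamma/10$-shadowed in $\Lambda$. After iterating, we may assume that the pair is at distance less than $\tau$ at times $0$ and $\ell$, and at distance $\gamma$ at some time in between. Let $B$ be a ball about $u$, of radius $\rho$, whose points follow $u$ within $\tau$ up to time $\ell$.

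Let $N_0(n)$ be defined as $N(\Lambda,n,\beta)$, but covering only the points whose first $n$ iterates avoid $B$. It is submultiplicative. Let $b\leq a$ be its growth rate.

\emph{Step 1: $b<a$.} Otherwise $N_0(n)\geq e^{an}$ for all $n$. So there are $(n,\beta/2)$-separated sets $E_n$, with at least $e^{an}$ points, whose first $n$ iterates avoid $B$. Put $\sigma=\min\{\rho,\beta/2\}$. Choose $\tau'$ so that $\tau'$-pseudo-orbits in $\Lambda$ are $\sigma/4$-shadowed, and $T$ so that any two points of $\Lambda$ are joined by such a pseudo-orbit with at most $T$ steps. Fix $L>T$ and $k\geq2$.

For $0<i<k$, $x\in E_{iL}$ and $y\in E_{(k-i)L}$, form the following loop. Go from $u$ to $x$, follow $x$ for $iL$ steps and return to $u$; then go to $y$, follow it for $(k-i)L$ steps and return to $u$. At least $(k-1)e^{akL}/T^4$ of these loops have the same four connecting times. Any two of them are at distance at least $\sigma$ at some time. This is clear if they have the same $i$. If $i<i'$, then the first loop makes its middle visit to $u$ while the second is still following its point $x$, outside $B$. Shadowing all concatenations gives
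$$e^{a(kL+4T)}\geq (k-1)e^{akL}/T^4,$$
which is false for large $k$.

\emph{Step 2.} Choose $L>\ell$ with $2N_0(L)<e^{aL}$, and then an integer $Q$ with
$$2N_0(L)^{1-1/Q}N(\Lambda,L,\beta)^{1/Q}<e^{aL}.$$
Let $n=mL$, with $m$ a multiple of $Q$, and divide the first $n$ iterates into $m$ blocks. The points that visit $B$ in at most $m/Q$ blocks are covered, at scale $\beta$, by a number of sets bounded by the $m$-th power of the left side above.

Let $E$ be a maximal $(n,\beta/2)$-separated set among the remaining points. Each $x\in E$ has at least $m/2Q$ visits to $B$ that are more than $\ell$ apart. At any subset of these visits, replace the next $\ell$ points of the orbit by those of $v$, and shadow the resulting $2\tau$-pseudo-orbit. Different subsets give orbits that are $\gamma/2$-separated. All of them stay within $2\gamma$ of the orbit of $x$, so different points of $E$ also give $\gamma/2$-separated orbits. Hence
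$$2^{m/2Q}\,\#E\leq e^{(a+o(1))n}.$$
Both parts of $\Lambda$ are thus covered at scale $\beta$ with growth rate less than $a$, a contradiction.
\end{proof}

\begin{proposition}\label{expansive}
If a class $\Lambda$ contains no $\beta$-small homoclinic pair for some $\beta>0$, then $f|_\Lambda$ is expansive.
\end{proposition}

\begin{proof}
We may assume that $\Lambda$ is infinite. Let $q\in\Lambda$ be a hyperbolic saddle. Take $\eps<\min\{\beta,\eps_0\}/5$ such that any half-orbit which stays $5\eps$-close to the orbit of $q$ is asymptotic to it. Let $\delta$ be given by stability, and let $\delta_1$ be much smaller than $\delta$. Choose $\theta<\eps$ such that every sequence $2\theta$-close to an orbit is a $\delta_1$-pseudo-orbit. Let $E\subset\Lambda$ be finite and $\theta/2$-dense, and let $Z\subset E^{\Z}$ be the subshift of $\delta_1$-pseudo-orbits.

We realize $Z$ in a perturbation of $f$. Take disjoint tiny squares about the points of $E$. For each allowed transition, take a horizontal strip in the first square and a vertical strip in the second, with the strips of each kind pairwise disjoint. There is a homeomorphism $g$ with $d(g,f)<\delta$ that maps each horizontal strip onto its vertical strip by an orientation-preserving hyperbolic affine map. Indeed, we can shrink the $f$-images of the horizontal strips to tiny discs, move their centres by \cite[Lemma 13]{NS}, and expand them again. Then $g$ has an invariant set conjugate to $Z$. Stability gives a continuous map $H$ on $Z$, carrying the shift to $f$, with $d(H(p),p_0)<2\eps$. Its image lies in $\Lambda$ by Lemma \ref{classes}.

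Call $p\in Z$ a \emph{code} of $x\in\Lambda$ if $d(p_j,f^j(x))<2\theta$ for all $j$. We claim that then $H(p)=x$. Given $L$, shadow very accurately a pseudo-orbit which comes from the orbit of $q$, follows $x$ for $|j|\leq L$, and returns to the orbit of $q$. We obtain $w\in\Lambda$, as close to $x$ as we wish, with a code $p'$ that agrees with $p$ for $|j|\leq L$. The orbits of $w$ and $H(p')$ are $4\eps$-close. Both are asymptotic to the orbit of $q$, with the same phases, in the past and in the future. So $H(p')=w$ by hypothesis. Letting $L\to\infty$ proves the claim.

Two points whose orbits are $\theta$-close have a common code, so they are equal.
\end{proof}

\section{Models of least entropy}

In this section $\Sigma$ is a closed oriented surface, possibly disconnected, $F$ is an orientation-preserving homeomorphism, and $P$ is a finite invariant set. We fix an ideal triangulation $\cT$ of $\Sigma\setminus P$. The \emph{star} of a vertex is the union of the closed triangles containing it.

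\begin{proposition}\label{model}
There is a universal constant $m$ with the following property. There are homeomorphisms $F_1$ and $g$, isotopic to $F$ relative to $P$, with $F_1$ as close to $F$ as we wish, such that:
\begin{enumerate}
\item $\htop(g)\leq\log\lambda(F,P)$;
\item for every $x$, the points $F_1(x)$ and $g(x)$ are joined by a chain of at most $m$ \emph{cells}, where a cell is a star or the image of a star under $F_1$.
\end{enumerate}
\end{proposition}

Make $\Sigma\setminus P$ hyperbolic by gluing ideal triangles with zero shear. On each component of the universal cover, $\cT$ becomes the Farey tessellation. Choose $F_1$ to be a diffeomorphism for this structure that is an isometry near the cusps, and let $\Phi$ be a lift of $F_1$. It is bi-Lipschitz, so it acts on the circles at infinity and on complete geodesics.

The Lipschitz constant of $\Phi$ is not under our control, so we measure errors by cells. Lifted cells are the stars of the ideal vertices and their images under $\Phi$. We call two points of the cover \emph{near} if they are joined by a chain of boundedly many cells. \emph{All bounds in this terminology are universal.}

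\begin{lemma}\label{near}
\begin{enumerate}
\item Points at bounded hyperbolic distance are near, and so are their images under $\Phi$.
\item If $x$ and $y$ are near, then every point of the segment $[x,y]$ is near them.
\item Geodesic segments whose corresponding endpoints are near or equal stay near each other. A point near a closed convex set is near its nearest-point projection to that set. A point near all three sides of a geodesic triangle is near its incentre.
\item If $x\in[a,b]$, where $a$ and $b$ may be ideal points, then $\Phi(x)$ is near $[\Phi(a),\Phi(b)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The stars of the Farey tessellation have a positive Lebesgue number, which gives (1). The \emph{hull} of a connected set, meaning the union of the triangles that meet it, is convex. Applying this to a chain of cells gives (2).

Item (3) follows from (1), (2) and three facts of hyperbolic geometry. Quadrilaterals are uniformly thin. A segment from a point to a convex set passes at bounded distance from the projection of the point. Given one point on each side of a triangle, the segment joining some two of them passes at bounded distance from the incentre.

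For (4), suppose that $\Phi(x)$ is outside the hull of $[\Phi(a),\Phi(b)]$. Then a boundary edge $e$ of this hull separates $\Phi(x)$ from the segment. So both $[a,x]$ and $[x,b]$ meet the curve $\Phi^{-1}(e)$, possibly at an ideal endpoint. By convexity, $x$ lies in a triangle $\Delta$ that meets $\Phi^{-1}(e)$. Thus $\Phi(\Delta)$ contains $\Phi(x)$ and meets $e$, which is a side of a triangle meeting $[\Phi(a),\Phi(b)]$.
\end{proof}

\begin{lemma}\label{lamination}
There is a geodesic lamination $\cL$, invariant under the mapping class of $F$, whose complementary regions are finitely many ideal polygons. It consists of the unstable laminations of the pseudo-Anosov pieces and finitely many other leaves.
\end{lemma}

\begin{proof}
Start with the canonical reducing curves and the unstable laminations \cite{CB}. In a pseudo-Anosov piece, the complementary regions are ideal polygons, once-punctured ideal polygons, and crowns around reducing curves. In a punctured polygon, join the puncture to every spike. In a crown, draw from every spike the geodesic that spirals to the left onto the closed boundary.

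On a periodic piece, the first return class is represented by an isometry of a hyperbolic metric in which all ends are cusps. This isometry preserves a decomposition into ideal polygons \cite{EP}. Add the arcs of this decomposition, spiralling to the left wherever they reach a reducing curve, and transport them to the other pieces in the orbit. All these choices are invariant, because $F$ preserves orientation and spiralling leaves are unaffected by twists along the reducing curves.
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
We define a lift of $g$, making all choices equivariantly.

\emph{Step 1: centres.} Let $R$ be a lifted complementary polygon, and let $R'$ be the polygon whose vertices are the images of those of $R$. The \emph{core} of $R$ is the convex hull of the incentres of the ideal triangles spanned by its vertices. It is a compact subset of the interior of $R$. By Lemma \ref{near}, $\Phi$ sends each of these incentres near the corresponding one in $R'$. Every point of the core is at bounded distance from a segment joining two incentres. So $\Phi$ sends the core of $R$ near the core of $R'$.

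Compose $\Phi$ with the projection onto the core of $R'$, and apply Brouwer's theorem around each cycle of polygons of the surface. We obtain points $c_R$ in the cores such that $\Phi(c_R)$ is near $c_{R'}$. The rays from $c_R$ to the vertices divide $R$ into triangles.

\emph{Step 2: leaves and rays.} Let $\sigma$ be a leaf or one of these rays, and let $\sigma'$ be the corresponding leaf or ray. Parametrize both by arclength, with corresponding orientations. Let $\sigma'(u(t))$ be the projection of $\Phi(\sigma(t))$ to $\sigma'$. By Lemma \ref{near}, these two points are near.

Backtracking is small: if $s<t$ and $u(s)>u(t)$, then $\sigma'(u(s))$ is near $\sigma'(u(t))$. Indeed, apply items (4) and (3) to the part of $\sigma$ before $\sigma(t)$. They show that $\sigma'(u(s))$ is near a point of $\sigma'$ lying before $\sigma'(u(t))$, and item (2) concludes. It follows that the non-decreasing function
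$$\bar u(t)=\tfrac12\Big(\sup_{s\leq t}u(s)+\inf_{s\geq t}u(s)\Big)$$
also gives a point near $\Phi(\sigma(t))$.

The functions $\bar u$ are uniformly Lipschitz and unbounded. On a ray, extend $\bar u$ as a constant for $t<0$. In the spirit of Gromov's averaging \cite{Gr}, convolve $\bar u$ with the kernel $e^{-|t|/\theta}/2\theta$. Choose one value of $\theta$, so small that the result $w$ always satisfies $|w-\bar u|\leq1$. Then $w$ is strictly increasing. On a ray, change $w$ on $[0,1]$ to be linear with $w(0)=0$. Define
$$g(\sigma(t))=\sigma'(w(t)).$$
This is a homeomorphism from $\sigma$ onto $\sigma'$, independent of the parametrizations, and $g(x)$ is near $\Phi(x)$.

The curves $\Phi(\sigma)$ are uniform quasi-geodesics. Hence $g$ is at a finite hyperbolic distance from $\Phi$, and the supremum and infimum above are attained in windows of fixed length. Since disjoint geodesics through nearby points stay close for a long time, $g$ is continuous on $\cL$. For the same reason, its values on two asymptotic sides of a triangle are asymptotic.

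\emph{Step 3: triangles.} Let $\Delta$ be one of the triangles of Step 1, with incentre $o$. The map $g$ takes its boundary to that of a triangle $\Delta'$, with incentre $o'$. By Lemma \ref{near}, $\Phi(o)$ is near $o'$.

The three bisectors from $o$ divide $\Delta$ into sectors, one over each side. Give a point in the sector over $\sigma$ the coordinates $(t,s)$, where $\sigma(t)$ is the foot of its perpendicular to $\sigma$, and $s\in[0,1]$ is its relative position on the perpendicular from $\sigma$ to the bisectors. These perpendiculars have universally bounded length, which tends to zero in the spikes.

Each bisector is identified, by taking feet, with the part of an adjacent side that goes from the incircle to the vertex. Use the map $g$ on this side to map the bisector to the corresponding bisector of $\Delta'$. This needs a correction at the start, so that $o$ goes to $o'$. The image of the point of tangency is near $o'$. So we can choose an initial interval whose endpoint is sent beyond the point of tangency in $\Delta'$, and whose whole image is near $o'$. Make the map linear on this interval. The resulting map of the bisector is still near $\Phi$.

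In the sector over $\sigma$, let $w(t)$ describe $g$ on $\sigma$, and let $b(t)$ describe the maps of the two bisectors. Set
$$g(t,s)=\big((1-s)w(t)+s\,b(t),\ s\big).$$
This extends $g$ to a homeomorphism $\Delta\to\Delta'$ which is near $\Phi$, by Lemma \ref{near}(1) and (2).

A sequence converging to a point of $\cL$ from infinitely many distinct triangles goes deeper and deeper into their spikes, where $b-w$ tends to zero. So $g$ is continuous everywhere. It is bijective, equivariant and at finite distance from $\Phi$. It therefore descends to a homeomorphism of $\Sigma$, isotopic to $F$ relative to $P$, which satisfies (2).

\emph{Step 4: entropy.} An iterate of $g$ preserves each line $s=\mathrm{const}$ in each sector, and also each of the finitely many additional leaves of $\cL$. Homeomorphisms of lines and circles carry no entropy. So an ergodic measure of positive entropy lives on the orbit of an unstable lamination $\cL_0$ of a pseudo-Anosov piece. Let $g^k$ be the first return to $\cL_0$, and let $\phi$ be the corresponding pseudo-Anosov map, of dilatation $\lambda_0\leq\lambda(F,P)^k$.

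The transverse measure of the stable lamination gives a monotone proper coordinate on each leaf of $\cL_0$. In these coordinates $\phi$ is affine with slope $\pm\lambda_0$, and $g^k$ differs from $\phi$ by a bounded amount. Hence $\phi^{-n}g^{kn}$ converges uniformly in these coordinates. The limit defines a semiconjugacy from $g^k|_{\cL_0}$ to $\phi$ which is monotone on leaves. Each fibre is a union of boundedly many compact intervals in leaves, and $g^k$ maps them homeomorphically to intervals in the next fibre. By Bowen's inequality \cite[Theorem 17]{Bo1}, the entropy of $g^k|_{\cL_0}$ is at most $\log\lambda_0$. The variational principle gives (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{NT}]
Fix a triangulation of $S$ with very small mesh. If $\eta$ is small, we can move its vertices slightly onto $P$, move its edges off the other points of $P$, and refine it to an ideal triangulation of $S\setminus P$. All cells then have diameter less than $\delta/2m$, and Proposition \ref{model} applies.
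\end{proof}

\section{Entropy of a stable diffeomorphism}

In this section we prove Theorem \ref{scale}. We will apply Proposition \ref{model} to a set of marked orbits, so we first explain how to bound $\lambda$.

\subsection{Counting homotopy classes}
Let $F$ be a homeomorphism of a surface with a discrete invariant set of marked points. Suppose that $F$ is differentiable in suitable charts at these points. Blow them up to boundary circles, fix a Riemannian metric, and fix a small $r>0$.

An \emph{$n$-tube} is a set with a lift $\tilde B$ to the universal cover such that $\tilde B$ and $\tilde F^n(\tilde B)$ have diameter less than $r$. If $B$ is an $n$-tube and $B'$ is an $n'$-tube, then $B\cap F^{-n}(B')$ is an $(n+n')$-tube. For a compact set $Z$, let $a(Z)$ be the upper exponential growth rate of the number of $n$-tubes needed to cover $Z$.

A set $B$ is covered by a bounded number of $n$-tubes if it has the following property.

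\begin{itemize}
\item[(T)] For all $x,y\in B$ there are paths $c_j$ from $F^j(x)$ to $F^j(y)$, $0\leq j\leq n$, such that $F(c_j)$ is homotopic to $c_{j+1}$ in the complement of the marked points, and $c_0,c_n$ have lifts of bounded diameter.
\end{itemize}

The next lemma is the argument of Bowen \cite{Bo2}.

\begin{lemma}\label{bowen}
If the surface $\Sigma$ is closed and $P$ is the marked set, then $\log\lambda(F,P)\leq a(Z)$ for some compact set $Z\subset\Sigma\setminus P$.
\end{lemma}

\begin{proof}
We may assume that $\lambda=\lambda(F,P)>1$. Take a closed curve $Z$ such that the length of the free homotopy class of $F^n(Z)$ grows like $\lambda^n$. Lift $Z$ to an arc. Its image under $\tilde F^n$ is connected, and its diameter is at least this length. This image is covered by boundedly many sets of diameter less than $r$ for each tube in a cover of $Z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scale} when $\Lambda=S$]
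By Lemma \ref{classes} and Theorem \ref{NT}, there is a finite union $P$ of hyperbolic saddle orbits, and a homeomorphism $g$ that has $f$ as a factor, with $\htop(g)\leq\log\lambda(f,P)$.

At each point of $P$ take $C^1$ coordinates whose axes are the local stable and unstable manifolds. Let $\beta$ be small, and let $B$ be a set whose iterates up to time $n$ have diameter at most $\beta$. Divide $B$ into boundedly many parts according to the signs ($+$, $-$ or $0$) of the coordinates at times $0$ and $n$, when these are defined.

Let $x,y$ belong to the same part. If $f^j(x)$ is very close to $P$, then $f^j(x)$ and $f^j(y)$ have the same signs. To see this for the unstable coordinate, iterate forward. Either both orbits stay in the charts until time $n$, or one of the unstable coordinates reaches a definite size, and then the other has the same sign. For the stable coordinate, iterate backward.

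Let $c_j$ be the straight segment when both points are in a chart, and the short geodesic otherwise. The small loop formed by $f(c_j)$ and $c_{j+1}$ either lies in a disc disjoint from $P$, or lies in a single quadrant or half-axis. In both cases it is trivial in $S\setminus P$, so (T) holds. By Lemma \ref{bowen},
$$\htop(f)\leq\htop(g)\leq\log\lambda(f,P)\leq h(S,\beta).\qedhere$$
\end{proof}

\subsection{Marking wandering orbits}
If $\Lambda\neq S$, periodic points cannot be dense in a neighbourhood of $\Lambda$. We mark wandering orbits instead, and make them periodic on another surface.

Let $F$ be an orientation-preserving homeomorphism of $S$, with a non-empty attractor $\cA$ and a non-empty repeller $\cR$ disjoint from it. Put $U=S\setminus(\cA\cup\cR)$. Let $K$ be the compact set of points of $U$ that neither tend to $\cA$ in the future nor to $\cR$ in the past.

The ends of $U$ are annuli. Indeed, let $A$ be a compact subsurface which is a trapping region for $\cA$. The orbit space of the basin of $\cA$, with $\cA$ removed, is a closed orientable surface of Euler characteristic $\chi(A)-\chi(F(A))=0$. No component lifts to a closed surface, since $S$ is connected. So no component is a sphere, all are tori, and each is covered by a set with coordinates
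$$(i,\theta,t)\in\Z/k\Z\times\mathbb{S}^1\times\R,\qquad F(i,\theta,t)=(i+1,\theta,t+1).$$
The same holds at $\cR$. Removing the far parts of these annuli leaves a compact \emph{middle part} of $U$, which every orbit meets during an interval of time.

Let $X\subset U$ be a finite union of orbits going from $\cR$ to $\cA$. By changing coordinates on the tori, we can put the points of $X$ in the ends at positions $(j,\theta,j)$, $j\in\Z$. We can also arrange that the passage from $\cR$ to $\cA$ is a translation near each orbit of $X$. So $X$ can be blown up, and $a(K)$ is defined.

\begin{lemma}\label{double}
Let $a>\max\{a(K),0\}$, and let $C\subset U$ be compact. There are a closed oriented surface $\Sigma$ containing a neighbourhood of $C\cup F(C)$, an orientation-preserving homeomorphism $F'$ of $\Sigma$ equal to $F$ on $C$, and a finite invariant set $P$ that agrees with $X$ on this neighbourhood, such that $\log\lambda(F',P)<a$.
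\end{lemma}

\begin{proof}
Take a second copy of $U$, with the opposite orientation and with the map $F^{-1}$. Let $N$ be a large multiple of all the periods $k$. Truncate both copies near $t=N$ in the ends at $\cA$, and glue them by
$$(i,\theta,t)\sim(-i,\theta,2N-t).$$
Do the same near $t=-N$ in the ends at $\cR$. The maps and the marked sets match, and we obtain $\Sigma$, $F'$ and $P$. The two middle parts are joined by long necks, on which $F'$ is a translation. We use a metric that is invariant under translation on the necks.

Choose $a'<a$ greater than $\max\{a(K),0\}$. For large $L$, the set $K$ is covered by fewer than $e^{a'L}$ open $L$-tubes. Their images under $F^L$ do the same for $F^{-1}$. For large $N$ all these sets are tubes in $\Sigma$.

Cut an orbit of $F'$ into blocks of length $L$, and choose a tube for each block in turn. If the block starts in one of the tubes above, there are at most $2e^{a'L}$ choices. If it lies in a neck, the previous tube leaves at most $C_0$ choices, with $C_0$ independent of $L$ and $N$. For any other block it leaves at most $C_1$ choices, with $C_1$ independent of $N$.

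An orbit segment in a middle part is close to $K$, except during a bounded time at its beginning and at its end. So each visit to a middle part contains boundedly many blocks of the third kind, and successive visits are at least $N$ steps apart. The proportion of such blocks tends to zero as $N\to\infty$. The growth rate of the number of tubes is therefore at most
$$\frac1L\log\big(2e^{a'L}+C_0\big)+o(1),$$
which is less than $a$ for large $L$ and then large $N$. Lemma \ref{bowen} concludes.
\end{proof}

To return from $\Sigma$ to $S$ we use the deformation theorem of Edwards and Kirby \cite{EK}, in the following form.

\begin{itemize}
\item[(E)] Let $C\subset U$ be a compact subsurface bounded by circles in the ends, and fix annuli around these circles. If a homeomorphism $g$ of $\Sigma$ is close enough to $F$ on the annuli, then $g|_C$ extends to a homeomorphism of $S$ which equals $F$ outside $C$ and the annuli, and is as close to $F$ as we wish on the annuli.
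\end{itemize}

From now on $\Lambda\neq S$ is an infinite class, since Theorem \ref{scale} is trivial for finite ones. It cannot be both an attractor and a repeller. Replacing $f$ by $f^{-1}$ if necessary, we assume that it is not a repeller. As there are finitely many classes, there are trapping regions $A^-\subset A^+$ such that $\Lambda$ is the maximal invariant set in $A^+\setminus A^-$. If $\Lambda$ is an attractor we take $A^-=\emptyset$. Let $\cR$ be the repeller dual to $A^+$.

Some orbit goes from $\cR$ to $\Lambda$. Hence every point that tends to $\Lambda$ in the past lies on arbitrarily fine pseudo-orbits coming from $\cR$. By shadowing, it is approximated by points coming from $\cR$. In particular,
\begin{equation}\label{nowhere}
\text{$\Lambda$ and its unstable set have empty interior.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{scale} when $\Lambda$ is not an attractor]
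Let $F=f$ and let $\cA$ be the attractor in $A^-$, so that $K=\Lambda$. By the argument above, applied in both time directions, the points going from $\cR$ to $\cA$ form a dense open subset of $U$.

Take $\eps$ small and let $\delta$ be given by stability. Let $C$ be as in (E) and contain the $\eps$-neighbourhood of $\Lambda$. Triangulate a large compact part of $U$, containing $C$, the annuli and their images in its interior. Choose the vertices in the dense set above, and let $X$ be the union of their orbits. Choose the mesh so small that chains of $m$ cells, starting in the image of $C$ or of the annuli, are small enough for (E) to produce a $\delta$-perturbation of $f$.

The set $X$ is at a positive distance from $\Lambda$. So there is $\beta>0$ such that short geodesics give (T) for every subset of $\Lambda$ whose iterates up to time $n$ have diameter at most $\beta$. Thus $a(\Lambda)\leq h(\Lambda,\beta)$.

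Given $a>h(\Lambda,\beta)$, apply Lemma \ref{double}. Move the edges of the triangulation off the other points of $P$, and complete it to an ideal triangulation of $\Sigma\setminus P$. Proposition \ref{model} gives $g$ with $\htop(g)<a$. By (E), there is a homeomorphism $G$ of $S$ with $G=g$ on $C$ and $d(G,f)<\delta$. If $h$ is its semiconjugacy to $f$, then $h^{-1}(\Lambda)\subset C$. Hence
$$\htop(f|_\Lambda)\leq\htop\big(G|_{h^{-1}(\Lambda)}\big)\leq\htop(g)<a.\qedhere$$
\end{proof}

\subsection{Attractors}
Suppose now that $\Lambda$ is an attractor. Wandering orbits never leave its neighbourhood, so we open a sink for them at a saddle, as in Smale's derived from Anosov construction \cite{Sm}. The point is to keep the scale $\beta$ fixed while this surgery shrinks.

By Lemma \ref{classes}, $\Lambda$ contains a horseshoe. Choose in it a periodic point $p$ with positive eigenvalues such that both stable separatrices of $p$ cross $W^u(p)$ transversally. Let $O$ be its orbit and $k$ its period.

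\begin{lemma}\label{dense}
The set $W^s(O)\setminus\Lambda$ is dense in the basin of $\Lambda$. Both stable separatrices of $p$ contain points outside $\Lambda$.
\end{lemma}

\begin{proof}
The horseshoe provides a closed disc $Q$, bounded by arcs of $W^s(p)$ and $W^u(p)$, and points $z_1,z_2\in W^u(p)$ with $z_1$ in the interior of $Q$ and $z_2\notin Q$. Since $\Lambda$ is an attractor, $W^u(p)\subset\Lambda$.

Let $D$ be an open disc in the basin and disjoint from $\Lambda$. By \eqref{nowhere}, it is enough to show that $D$ meets $W^s(O)$. The points $z_1$ and $z_2$ are asymptotic in the past. So there are arbitrarily fine pseudo-orbits of the same length $n$ from the centre of $D$ to $z_1$ and to $z_2$. By shadowing, $f^n(D)$ meets both the interior and the exterior of $Q$. It is connected and disjoint from $\Lambda$, so it meets a stable arc of $\partial Q$. This proves the first assertion. The second follows because, by the inclination lemma, each separatrix accumulates on all of $W^s(p)$.
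\end{proof}

\begin{proof}[Proof of Theorem \ref{scale} when $\Lambda$ is an attractor]
Take $\eps$ so small that $O$ is the only orbit staying within $2\eps$ of $O$, and let $\delta$ be given by stability.

\emph{Step 1: the sink.} By the Hartman--Grobman theorem, there are topological coordinates $(i,x,y)\in\Z/k\Z\times[-4,4]^2$ around $O$ in which $f(i,x,y)=(i+1,x/2,2y)$. Fix an odd increasing homeomorphism $\psi$ of $\R$ whose only fixed points are $0$ and $\pm1$, with $\psi(y)=y/2$ near $0$ and $\psi(y)=2y$ for $|y|\geq2$. Fix a continuous function $\chi$ with values in $[0,1]$, equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. For small $\xi>0$ put
$$F(i,x,y)=\big(i+1,\ x/2,\ \chi(x)\,\xi\psi(y/\xi)+(1-\chi(x))\,2y\big),$$
and $F=f$ elsewhere. Then $\cA=O$ is a sink of $F$, and it attracts the strip $\{|x|\leq1,\ |y|<\xi\}$. As $\xi\to0$, the map $F$ tends to $f$, and the set $K$ is contained in arbitrarily small neighbourhoods of $\Lambda$. Therefore
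\begin{equation}\label{usc}
\limsup_{\xi\to0}h(K,\beta)\leq h(\Lambda,\beta/2)\qquad\text{for every }\beta>0,
\end{equation}
where the entropy on the left is that of $F$.

\emph{Step 2: the marked orbits.} In the coordinates $(x,y/\xi)$, the dynamics on the strip does not depend on $\xi$. Fix a triangulation of the orbit torus of the sink whose vertices have $x\neq0$. Take it so fine that, in its lift to the end, chains of $m$ cells are small enough for (E) and for the discs bounded by a level $t=\mathrm{const}$ to remain trapping. This condition is independent of $\xi$ and of the level. Let $X_1$ be the union of the $F$-orbits represented by the vertices.

Only finitely many values of $(i,x)$, modulo the dynamics, occur in $X_1$. We are free to change the coordinate $x$ by homeomorphisms compatible with the dynamics, and we do this before defining $F$. By Lemma \ref{dense}, we can thus assume that the corresponding points $(i,x,0)$ lie outside $\Lambda$. For small $\xi$, the backward orbits in $X_1$ then follow these finitely many fixed orbits to $\cR$.

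Next choose a compact subsurface $C^+$ of the basin of $\Lambda$, bounded by circles in the ends at $\cR$ and containing the $\eps$-neighbourhood of $\Lambda$. Triangulate a larger compact part of the basin with small mesh, as in the previous case and independently of $\xi$. By Lemma \ref{dense} we can take the vertices in $W^s(O)\setminus\Lambda$, and we keep the edges away from $O$. Let $X_0$ be the union of the orbits of these vertices. For small $\xi$ they are also orbits of $F$.

Put $X=X_0\cup X_1$. There is $c>0$, independent of $\xi$, such that every point of $X$ either is at distance at least $c$ from $\Lambda$, or lies in
$$\{|x|\leq1/4,\ |y|<\xi\}.$$

\emph{Step 3: a uniform scale.} We claim that there is $\beta>0$ such that $a(K)\leq h(K,\beta)$ for all small $\xi$. Let $B\subset K$ have iterates of diameter at most $\beta$ up to time $n$. Divide $B$ according to the sign of $y$ at time $n$, when it is defined. For two points in the same part, let $c_j$ be the straight segment when both iterates are in the same chart, and the short geodesic otherwise.

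If $\beta$ is small, independently of $\xi$, the loop formed by $F(c_j)$ and $c_{j+1}$ lies in a small disc close to $\Lambda$. This disc contains no point of $X$ unless it is close to the segment $\{|x|\leq1/4,\ y=0\}$. In that case both orbits satisfy $|y|\geq\xi$, because they belong to $K$. They also have the same sign of $y$. Indeed, this sign is constant until one of them reaches $|y|\geq1/2$, when the signs agree by closeness, or else until time $n$. Since $F$ preserves the conditions $y\geq\xi$ and $y\leq-\xi$ there, the loop lies in a small convex set disjoint from $X$. So (T) holds, and the claim follows.

\emph{Step 4: the perturbation.} Let $a>h(\Lambda,\beta/2)$. By \eqref{usc} and Step 3, we can fix $\xi$ with $a(K)<a$ and $d(F,f)<\delta/2$. Choose a level in the end at the sink, so deep that the discs it bounds, together with several fundamental annuli around it, lie inside the small triangles containing the points of $O$. Let $C$ be $C^+$ with these open discs removed. On those fundamental annuli, use the lift of the triangulation of the torus.

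Apply Lemma \ref{double}, complete the two triangulations to an ideal triangulation, and let $g$ be given by Proposition \ref{model}. Then $\htop(g)<a$. A chain of $m$ cells starting in $F(C)$ cannot cross the finely triangulated annuli, so it has small diameter in $S$. By (E), $g|_C$ extends to a homeomorphism $G$ of $S$, with $d(G,f)<\delta$, for which the removed discs are trapping.

Let $h$ be the semiconjugacy from $G$ to $f$. Every ergodic measure on $\Lambda$ lifts to an ergodic measure $\nu$ on $h^{-1}(\Lambda)\subset C^+$. If $\nu$ gives positive mass to the discs, it is supported on them. Its image then lives on orbits that stay within $2\eps$ of $O$, and so it has zero entropy. Otherwise $\nu$ is an invariant measure of $g$. By the variational principle, $\htop(f|_\Lambda)<a$. We conclude that $\htop(f|_\Lambda)=h(\Lambda,\beta/2)$.
\end{proof}

\section{Topological hyperbolicity}

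In this last section we assemble the previous results.

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{scale} and Propositions \ref{eden} and \ref{expansive}, every chain recurrent class is expansive. By Lemma \ref{classes}, there are finitely many classes and each has the shadowing property. They are compact and disjoint, so their union $\Omega(f)$ has both properties.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corL}]
A homeomorphism with the shadowing property and an expansive non-wandering set has the L-shadowing property, by \cite[Theorem 4.1]{ACCV}. The second assertion is the spectral decomposition of a topologically hyperbolic homeomorphism \cite{AH}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corA}]
Suppose that $f$ is topologically stable. One of the finitely many classes has non-empty interior, so it equals $S$ by \eqref{nowhere}. Thus $f$ is expansive and has the shadowing property. By Hiraide \cite{Hi}, such a surface homeomorphism is conjugate to a hyperbolic automorphism of the torus. The converse is Walters' theorem \cite{W1}, since topological stability is invariant under conjugacy.
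\end{proof}

Proposition \ref{model} holds for all orientation-preserving homeomorphisms. The smoothness of $f$ was used to find periodic points near which the dynamics is that of a saddle. This suggests the following problem.

\begin{question}
Does Theorem \ref{main} hold for every homeomorphism of a closed surface?
\end{question}

\end{document}
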